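# Abnormal extremals obstruct analytic hypoellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Laplacian of a real-analytic sub-Riemannian structure is hypoelliptic, but its harmonic functions need not be analytic. A conjecture going back to Treves predicts that analyticity fails whenever there is a nontrivial abnormal extremal.

We prove this for every analytic bracket generating distribution and every analytic metric on it, provided that the volume defining the Laplacian is generic. Nothing is assumed about the dimension, the rank, the step, or the degeneracy of the extremal. In explicit one-parameter families of operators, the possible exceptions form a set of capacity zero. These families cover rank-varying structures, in particular almost-Riemannian ones, and give the optimal Gevrey exponent in step two.

We also show that a geodesic which is both normal and abnormal produces, for every analytic volume, solutions of the heat equation that are not analytic in space.

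## 1 Introduction

A sub-Riemannian structure on an $n$-dimensional manifold is given locally by bracket generating vector fields $X_1,\dots,X_m$, regarded as an orthonormal frame. Almost-Riemannian structures correspond to $m=n$, with the fields independent on a dense set. Once a volume $\mu$ is chosen, the structure has a Laplacian $\Delta_\mu$, which is hypoelliptic by Hörmander's theorem [13].

When all the data are analytic, one would like to know whether the solutions of $\Delta_\mu u=0$ are analytic. They are in the contact case, by the theorems of Treves [21] and Tartakoff [20]. They need not be for the operator of Baouendi and Goulaouic [3],
$$\partial_x^2+\partial_y^2+x^2\partial_z^2 .$$
In their study of three-dimensional almost-Riemannian structures, Boscain, Charlot, Gaye and Mason [4] note that the $y$-axis is an abnormal minimizer in this example. They point to an apparent link between abnormal minimizers and the loss of analyticity.

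This link is the subject of a conjecture of Treves [21, 22]. It states that analytic hypoellipticity fails when the characteristic manifold contains a curve symplectically orthogonal to it. For independent vector fields, such curves are exactly the abnormal extremals [14].

Métivier [15] proved the loss of analyticity for a class of operators with non-symplectic double characteristics. Christ [8] proved the conjecture for two independent vector fields in $\mathbb R^3$. Many models have been treated by separation of variables [5, 6, 7, 10, 12, 17]. That method leads to nonlinear eigenvalue problems, which are difficult in more than one variable. The sufficiency part of the stratified conjecture of [22] is false [2]. To our knowledge, all earlier results in the direction of necessity require low dimension, a special form of the operator, or a nondegeneracy condition.

In this paper the vector fields and the abnormal extremal are arbitrary. We prove the following.

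- For a generic analytic volume $\mu$, the operator $\Delta_\mu$ is not analytic hypoelliptic on any open set that meets a nontrivial abnormal extremal with minimal control (Theorem 1). This covers all abnormal minimizers and, for independent vector fields, all nontrivial abnormal extremals. The same holds for the sum of squares $\sum(e^\psi X_j)^2$ with generic $\psi$.
- Every nontrivial abnormal extremal gives a horizontal vector field $Y$ such that $\Delta_\mu+\kappa Y$ is not analytic hypoelliptic, for all $\kappa\in\mathbb C$ outside a set of capacity zero (Theorem 2).
- After almost any increase of the cometric in the direction of $Y$, there are harmonic functions outside any given Gevrey class $G^s$ with $s<2$ (Theorem 3). The exponent 2 is optimal.
- If a normal geodesic is also abnormal, then for every $\mu$ the heat equation has solutions that are not analytic in space (Theorem 4).

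Thus the link suggested in [4] holds in all dimensions for generic volumes, and the obstruction does not depend on the optimality of the extremal. We do not prove that the exceptional sets are empty, except in the presence of a symmetry (Corollary 1). For one prescribed operator the conjecture is therefore not settled here.

The proof uses no eigenvalue problem. For large $\kappa$, the equation $(\Delta_\mu+\kappa Y)u=0$ transports wave packets along $Y$. Because the curve is abnormal, a packet of frequency $\tau$ is transported as soon as $\kappa\gg\tau$. If solutions were analytic for many bounded values of $\kappa$, the transmitted amplitude would be exponentially small for those values. This amplitude is a bounded holomorphic function of $\kappa$, and its smallness would propagate beyond $\kappa=\tau$.

This use of a complex parameter is in the spirit of the Hartogs–Bernstein theorems on separate analyticity. Generic failure of analytic hypoellipticity was proved by Christ [9] for degenerate pairs of vector fields in the plane, where there are no nontrivial abnormal extremals.

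**Structure of the paper.** Section 2 fixes the definitions. Section 3 gives a local representation along an abnormal extremal. Section 4 proves the two main theorems. Section 5 treats changes of the metric, and Section 6 the heat equation. Appendix A contains the potential theory that we use.

## 2 Basic Definitions

Manifolds, bundles and volumes are real-analytic throughout.

**Definition 1.** A *sub-Riemannian structure* on $M$ consists of a Euclidean vector bundle $E$ of rank $m$ and a bundle morphism $\mathfrak f:E\to TM$, such that the images of the local sections of $E$ are bracket generating. An *orthonormal frame* $X_1,\dots,X_m$ is the image of a local orthonormal frame of $E$. The *step* at $p$ is the least $r$ such that the brackets of length at most $r$ span $T_pM$.

The horizontal gradient of $\varphi$ is the vector field $\nabla\varphi=\sum_j(X_j\varphi)X_j$. We also regard it as a first order operator.

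### 2.1 Abnormal extremals

Let $h_j(\lambda)=\langle\lambda,X_j\rangle$ on $T^*M$, and let $\vec h_j$ be its Hamiltonian vector field. An *abnormal extremal* with control $u\in L^\infty$ is a Lipschitz curve $\lambda(t)\in T^*M\setminus 0$ such that
$$\dot\lambda=\sum_j u_j\,\vec h_j(\lambda),\qquad h_1(\lambda)=\dots=h_m(\lambda)=0 .$$
It is *nontrivial* if its projection $\gamma$ to $M$ is not constant. It *meets* a subset of $M$ if $\gamma$ does.

The control is *minimal* if, for almost every $t$, the vector $u(t)$ is orthogonal to $\ker\mathfrak f$. Equivalently, $u_j(t)=\langle\xi,X_j(\gamma(t))\rangle$ for some covector $\xi$. This is automatic when the $X_j$ are independent. It also holds for every optimal control, hence for abnormal minimizers. We refer to [1] for background.

### 2.2 Operators and regularity

A *horizontal operator* is an expression $B=\sum_j b_jX_j+b_0$ with analytic complex coefficients. We consider operators that are locally of the form
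$$P=\sum_{j=1}^m X_j^2+B,\qquad B\text{ horizontal}. \tag{1}$$
The Laplacian $\Delta_\mu=\operatorname{div}_\mu\nabla$ is one of them. For a real function $\psi$,
$$\Delta_{e^\psi\mu}=\Delta_\mu+\nabla\psi,\qquad \sum_j(e^\psi X_j)^2=e^{2\psi}\Big(\sum_jX_j^2+\nabla\psi\Big). \tag{2}$$

A function is of Gevrey class $G^s$ if locally $|\partial^\alpha u|\le C^{|\alpha|+1}|\alpha|^{s|\alpha|}$. Thus $G^1$ is the analytic class.

**Definition 2.** Let $1\le\sigma\le s$. An operator $L$ is *$(\sigma,s)$-regular at $p$* if every distribution $u$ such that $Lu$ is $G^\sigma$ near $p$ is itself $G^s$ near $p$. It is *analytic hypoelliptic* on an open set if it is $(1,1)$-regular at each point of that set.

**Remark 1.** All the operators below have a noncharacteristic direction at $p$. By the Cauchy–Kovalevskaya theorem, $Lv=g$ has an analytic solution near $p$ for every analytic $g$. So if $L$ is not $(1,s)$-regular at $p$, the homogeneous equation $Lu=0$ has a local solution that is not $G^s$ near $p$.

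To speak of generic volumes, fix a real Banach algebra $\mathcal A$ of analytic functions on $M$. We require that it contain the constants, embed continuously in $C^\infty(M)$, and contain a system of local coordinates at each point. For compact $M$, one can take the functions with a bounded holomorphic extension to a fixed small complex neighborhood. In general, one can embed $M$ analytically in $(-1,1)^d$ and restrict to $M$ the real power series that converge absolutely on the closed polydisc of radius 2, with the quotient norm.

**Definition 3.** A property holds for *generic* $\psi$ if it holds on a residual subset of $\mathcal A$.

A *polar* subset of $\mathbb C$ is a set of logarithmic capacity zero. Countable unions of compact polar sets are polar and have Hausdorff dimension zero [18].

## 3 Local Representations

We first replace an arbitrary abnormal extremal by an analytic one, and then straighten it.

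**Definition 4.** An *abnormal field at $p$* is a vector field $Y=\sum_ja_jX_j$, with real analytic coefficients and $Y(p)\ne0$, with the following property. For small times, its integral curve $\gamma$ through $p$ is the projection of an abnormal extremal with control $a(\gamma(t))$.

**Proposition 1.** *If an open set $U$ meets a nontrivial abnormal extremal, there is an abnormal field $Y$ at some point of $U$. If the control of the extremal is minimal, one can take $Y=\nabla\varphi$, with $\varphi$ analytic and $a_j=X_j\varphi$.*

**Proof.** This is a stratification argument of a standard kind. Let $(\lambda,u)$ be the extremal and $\gamma$ its projection. The times with $\gamma(t)\in U$ and $\dot\gamma(t)\neq0$ have positive measure, since otherwise $\gamma$ would be constant. We may therefore assume that $U$ is a connected chart carrying an orthonormal frame.

For the first assertion, let $R(q)$ be the identity of $\mathbb R^m$. For the second, let $R(q)\xi=(\langle\xi,X_j(q)\rangle)_j$. There is a set $T$ of times, of positive measure, at which $\gamma(t)\in U$, the Hamiltonian equation holds, $\dot\gamma(t)\ne0$, and $u(t)$ lies in the range of $R(\gamma(t))$.

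Consider the connected analytic submanifolds $W\subset T^*U$ for which $T_W=\{t\in T:\lambda(t)\in W\}$ has positive measure, and choose one of least dimension. After shrinking $W$, we may assume that it is defined in an open set by analytic equations $k_1=\dots=k_d=0$ with independent differentials.

An analytic function $F$ on $W$ that vanishes at $\lambda(t)$ for a set of $t\in T_W$ of positive measure vanishes identically. Otherwise its zeros would be covered by countably many hypersurfaces of $W$, given in charts by $\{\partial^\alpha F=0,\ d\partial^\alpha F\neq0\}$. This would contradict the minimality of $\dim W$. In particular, all the $h_j$ vanish on $W$.

At a point of $W$ above $q$, consider the linear system in $\xi$
$$\sum_j(R(q)\xi)_j\,\vec h_j(k_i)=0,\qquad i=1,\dots,d. \tag{3}$$
By the previous paragraph, applied to a minor, its rank at $\lambda(t)$ is maximal for almost every $t\in T_W$. Choose such a time $t_0$ that is not isolated in $T_W$. Each $k_i(\lambda(t))$ has zero derivative at $t_0$. Hence any $\xi$ with $R(\gamma(t_0))\xi=u(t_0)$ solves (3) at $\lambda(t_0)$. Since the rank is locally constant, this solution extends analytically to a neighborhood of $\lambda(t_0)$ in $W$.

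The resulting field $\sum_j(R\xi)_j\vec h_j$ is tangent to $W$. Its integral curve through $\lambda(t_0)$ is an analytic abnormal extremal, with control $R\xi(t)$ and with nonzero velocity at $p=\gamma(t_0)$.

Choose coordinates $(y,x)\in\mathbb R\times\mathbb R^{n-1}$ in which its projection is $t\mapsto(t,0)$. For the first assertion take $a_j(y,x)=\xi_j(y)$. For the second, write $\xi=\xi_0\,dy+\sum_i\xi_i\,dx_i$ and take
$$\varphi(y,x)=\int_0^y\xi_0(t)\,dt+\sum_i\xi_i(y)x_i .$$
Then $d\varphi=\xi$ along the curve, so $(X_j\varphi)_j$ is its control. ∎

**Lemma 1.** *Let $Y$ be an abnormal field at $p$. There are analytic coordinates $(y,x)\in\mathbb R\times\mathbb R^{n-1}$ centered at $p$ such that, with $z=x_{n-1}$,*
$$Y=\partial_y,\qquad X_jz=0\ \text{ on }\{x=0\},\quad j=1,\dots,m. \tag{4}$$

**Proof.** Choose coordinates with $Y=\partial_y$. Where all the $h_j$ vanish, $\sum a_j\vec h_j$ is the Hamiltonian field of $\sum a_jh_j=\langle\lambda,\partial_y\rangle$. Hence the abnormal covector has constant components along the $y$-axis, and its $dy$ component is zero. A linear change of $x$ turns it into $dz$. ∎

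In particular, the step at $p$ is at least 2.

**Remark 2.** At a type-1 point, the local representation of [4] is
$$X_1=\partial_x,\qquad X_2=\alpha\partial_y+x\bar\beta\partial_z,\qquad X_3=x\bar\nu\partial_z .$$
If the coefficients are analytic and $\bar\nu(0)\ne0$, then $X_2-(\bar\beta/\bar\nu)X_3=\alpha\partial_y$ is an abnormal field, with covector $dz$. Its control is not minimal when $\bar\beta(0)\neq0$. Theorems 2 and 3 below apply in either case.

## 4 Failure of analytic hypoellipticity

The main results of the paper are the following two theorems.

**Theorem 1.** *Consider an analytic sub-Riemannian structure on $M$ and an operator $P$ on $M$ that is locally of the form (1). For generic $\psi$ the following holds. Every open set that meets a nontrivial abnormal extremal with minimal control contains a point at which some local solution of*
$$(P+\nabla\psi)u=0$$
*is not analytic.*

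*In particular, for generic $\psi$, the Laplacian $\Delta_{e^\psi\mu}$ is not analytic hypoelliptic on any such open set. If $X_1,\dots,X_m$ is a global frame, the same is true of $\sum_j(e^\psi X_j)^2$.*

**Theorem 2.** *Let $Y$ be an abnormal field at $p$, and let $r$ be the step at $p$. Let $P$ be of the form (1) and let $c$ be analytic near $p$. Suppose that*
$$1\le\sigma\le s<1+\frac\sigma r. \tag{5}$$
*Then the set of $\kappa\in\mathbb C$ for which $P+\kappa(Y+c)$ is $(\sigma,s)$-regular at $p$ is polar.*

**Remark 3.** The analytic case $\sigma=s=1$ always satisfies (5). For $\sigma=s$, the condition is $s<r/(r-1)$. For $r=2$ this range is optimal, because the operators (1) with real coefficients are $G^s$-hypoelliptic for $s\ge r$ [11].

### 4.1 Wave packets

We work in the coordinates of Lemma 1 and set
$$\Omega=\{|y|<\ell,\ |x|<\ell\},\qquad \omega=\Omega\cap\{|y|<\ell/2\},\qquad Q_N=\{|y|<1/N,\ |x|<1/N\}.$$
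Here $N>2/\ell$ is an integer. We take $\ell$ so small that, near $\overline\Omega$, the data are analytic and the step is at most $r$. The norm $\|\cdot\|$ and the product $\langle\cdot,\cdot\rangle$ are those of $L^2$ for Lebesgue measure, and the Fourier transform is unitary.

Let $\mathcal G_\sigma$ be the Banach space of functions on $\mathbb R^n$ with
$$\|g\|_\sigma=\big\|e^{|\xi|^{1/\sigma}}\hat g\big\|<\infty .$$
Its elements are of class $G^\sigma$. We say that $L$ satisfies $(R_N)$ if, whenever $u\in L^2(\omega)$, $g\in\mathcal G_\sigma$ and $Lu=g$ in $\omega$, the function $u$ is smooth on $Q_N$ and
$$\sup_{Q_N}|\partial^\alpha u|\le N^{|\alpha|+1}|\alpha|^{s|\alpha|}\big(\|u\|_{L^2(\omega)}+\|g\|_\sigma\big)\quad\text{for all }\alpha. \tag{$R_N$}$$
This condition becomes weaker as $N$ grows. The next lemma is a classical step; compare [15, 16].

**Lemma 2.** *If $L$ is $(\sigma,s)$-regular at $0$, it satisfies $(R_N)$ for some $N$.*

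**Proof.** The pairs $(u,g)$ above form a Banach space. Let $C_N$ be the set of pairs such that $u$ is smooth on $Q_N$ and $|\partial^\alpha u|\le N^{|\alpha|+1}|\alpha|^{s|\alpha|}$ there, for all $\alpha$. These sets are closed, convex and symmetric, and they cover the space. By Baire's theorem, one of them contains a ball centered at zero. Homogeneity gives $(R_N)$ with a larger $N$. ∎

Fix $\eta\in C_c^\infty(\mathbb R^{n-1})$, supported in the unit ball, with $\|\eta\|=1$. For large $\tau$ put
$$e_\tau(x)=\tau^{(n-1)/4}\,\eta(\sqrt\tau\,x)\,e^{i\tau z}.$$
Let $S$ be the following finite difference in the variable $z$:
$$Su=\tfrac14\big(2u(z)-u(z+h)-u(z-h)\big),\qquad h=\pi/\tau .$$
Given $N$ and $0<\beta<1/s$, fix a nonnegative $\chi\in C_c^\infty(-1/N,1/N)$ with integral 1, and put
$$k=\lfloor\tau^\beta\rfloor,\qquad w_\tau=\chi(y)\,S^ke_\tau .$$
Since $kh\to0$, the function $w_\tau$ is supported in $Q_N$ for large $\tau$. From now on, constants do not depend on $\tau$.

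**Lemma 3.** *Let $\rho=\rho(y)\in C_c^\infty(-\ell,\ell)$. For large $\tau$:*

*(i) $\|X_j(\rho e_\tau)\|\le C\sqrt\tau$ and $\|X_j^2(\rho e_\tau)\|\le C\tau$.*

*(ii) $\|w_\tau\|\le C$, and $\langle\rho e_\tau,w_\tau\rangle\to\int\rho\chi\,dy$ as $\tau\to\infty$.*

*(iii) If $L$ satisfies $(R_N)$ and $Lu=g$ in $\omega$, then*
$$|\langle u,w_\tau\rangle|\le Ce^{-2k}\big(\|u\|_{L^2(\omega)}+\|g\|_\sigma\big).$$
*The constant and the threshold for $\tau$ do not depend on $L$, $u$ or $g$.*

**Proof.** (i) We have $e^{-i\tau z}X_je^{i\tau z}=X_j+i\tau X_jz$, and $X_jz$ vanishes at $x=0$ by (4). In the variables $(y,\sqrt\tau x)$, this operator is therefore $\sqrt\tau$ times a first order operator whose coefficients, with their derivatives, are uniformly bounded for $|\sqrt\tau x|\le1$. Both estimates follow.

(ii) The operator $S$ is the Fourier multiplier $\sin^2(h\xi_z/2)$, so it is a self-adjoint contraction. Moreover
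$$\langle e_\tau,S^ke_\tau\rangle=\int\cos^{2k}\Big(\frac{\pi\zeta_z}{2\sqrt\tau}\Big)|\hat\eta(\zeta)|^2\,d\zeta=1+O(k/\tau),$$
because $0\le1-\cos^{2k}t\le kt^2$.

(iii) Since $Su=-\frac14\int_{-h}^h(h-|t|)\,\partial_z^2u(z+t)\,dt$, on the support of $\chi e_\tau$ we have
$$|S^ku|\le(h/2)^{2k}\sup_{Q_N}|\partial_z^{2k}u|\le N\Big(\frac{\pi N(2k)^s}{2\tau}\Big)^{2k}\big(\|u\|_{L^2(\omega)}+\|g\|_\sigma\big).$$
The fraction tends to zero, since $\beta s<1$. It remains to write $\langle u,w_\tau\rangle=\langle S^ku,\chi e_\tau\rangle$. ∎

Estimate (i) is where the abnormal extremal is used. Without the second condition in (4), the bounds would be $\tau$ and $\tau^2$.

### 4.2 The main estimate

We identify a horizontal operator with its list of coefficients, analytic near $\overline\Omega$. We write $|B|$ for the largest of their supremum norms on $\overline\Omega$.

Fix $P$ of the form (1). Let $\mathcal R_N$ be the closure, among horizontal operators and for this norm, of
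$$\{B:\ |B|\le N,\ P+B\text{ satisfies }(R_N)\}.$$
Let $Z=Y-1=\sum_j a_jX_j-1$.

**Proposition 2.** *Assume (5). Fix $N$, a number $A\ge0$, and a compact nonpolar set $K\subset\mathbb C$. Let $Z_\tau$ be horizontal operators with real coefficients, which differ from those of $Z$ by $O(1/\tau)$ in $C^1(\overline\Omega)$. Then for every large $\tau$ there is $\kappa\in\tau^{-A}K$ such that $\kappa Z_\tau\notin\mathcal R_N$.*

**Proof.** By (5), we can choose $\beta<1/s$ with $\beta(1+\sigma/r)>1$. Take $k$ and $w_\tau$ as above, and put $\Lambda=k^{\sigma/r}$. Since $\sigma\le s$ and $r\ge2$,
$$\Lambda^2\le\tau,\qquad \frac{k\Lambda}{\tau\log^2\tau}\longrightarrow\infty. \tag{6}$$

*Step 1: an auxiliary operator.* Write $\|Xu\|^2=\sum_j\|X_ju\|^2$. Let $V$ be the closure of $C_c^\infty(\Omega)$ for the norm $(\|Xu\|^2+\|u\|^2)^{1/2}$, and let $V^*$ be its antidual. Functions on $\Omega$ are extended by zero.

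Let $\Pi$ be the Fourier projection onto $\{|\xi|\le k^\sigma\}$, and put
$$\mathfrak q(u)=\|Xu\|^2+\Lambda^2\|\Pi u\|_{L^2(\mathbb R^n)}^2 .$$
The subelliptic estimate of Rothschild and Stein [19] states that
$$\|u\|_{H^{1/r}}^2\le C\big(\|Xu\|^2+\|u\|^2\big),\qquad u\in V.$$
Splitting the frequencies at $k^\sigma$ gives $\Lambda^2\|u\|^2\le\Lambda^2\|\Pi u\|^2+\|u\|_{H^{1/r}}^2$. Hence, for large $\tau$,
$$\Lambda^2\|u\|^2\le C\,\mathfrak q(u). \tag{7}$$

For a horizontal operator $B$ define
$$H(B)=-P-B+\Lambda^2\Pi:\ V\to V^* .$$
Writing $P=-\sum X_j^*X_j+B_0$ with $B_0$ horizontal, we have
$$\langle H(B)u,u\rangle=\mathfrak q(u)-\langle(B_0+B)u,u\rangle .$$
By (7), every horizontal $B$ satisfies
$$|\langle Bu,u\rangle|\le C|B|\,\mathfrak q(u)^{1/2}\|u\|\le C'|B|\,\Lambda^{-1}\mathfrak q(u).$$
Thus there is $c_0>0$ such that, for large $\tau$ and $|B|\le c_0\Lambda$, we have $\operatorname{Re}\langle H(B)u,u\rangle\ge \mathfrak q(u)/2$. By the Lax–Milgram lemma $H(B)$ is then invertible, and
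$$\|H(B)^{-1}\|_{L^2\to L^2}\le C\Lambda^{-2},\qquad |B|\le c_0\Lambda. \tag{8}$$

*Step 2: invertibility in a half-plane.* The first order part of $Z_\tau$ is a real vector field with divergence $O(1/\tau)$. Its zero order part is $-1+O(1/\tau)$. Hence $\operatorname{Re}\langle Z_\tau u,u\rangle\le-\|u\|^2/2$ for large $\tau$. For $\operatorname{Re}\kappa>0$ it follows that
$$\begin{aligned}
\operatorname{Re}\big(\kappa^{-1}\langle H(\kappa Z_\tau)u,u\rangle\big)
&\ge\frac{\operatorname{Re}\kappa}{|\kappa|^2}\,\mathfrak q(u)-\frac{C_1}{|\kappa|}\,\mathfrak q(u)^{1/2}\|u\|+\frac12\|u\|^2\\
&\ge\frac{\operatorname{Re}\kappa}{2|\kappa|^2}\,\mathfrak q(u)+\Big(\frac12-\frac{C_1^2}{2\operatorname{Re}\kappa}\Big)\|u\|^2 .
\end{aligned}$$
Put $\kappa_0=2C_1^2$. For $\operatorname{Re}\kappa>\kappa_0$, the operator $H(\kappa Z_\tau)$ is invertible and
$$\|H(\kappa Z_\tau)^{-1}\|_{L^2\to L^2}\le 4/|\kappa|. \tag{9}$$

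*Step 3: the transmitted amplitude.* Fix $\rho_0\in C_c^\infty(-\ell,\ell)$ equal to 1 on $[-\ell/2,\ell/2]$. Put
$$v=\rho_0(y)e^ye_\tau,\qquad F=-Zv=-\rho_0'(y)e^ye_\tau .$$
Then $\|F\|\le C$ and $F=0$ on $\omega$. Define
$$f_\tau(\kappa)=\kappa\,\big\langle H(\kappa Z_\tau)^{-1}F,\,w_\tau\big\rangle .$$
By (8) and (9), there is $c_1>0$ such that $f_\tau$ is holomorphic, and bounded uniformly in $\tau$, on
$$\{|\kappa|<c_1\Lambda\}\cup\{\operatorname{Re}\kappa>\kappa_0\}.$$

We have
$$H(\kappa Z_\tau)v=\kappa F-\kappa(Z_\tau-Z)v-Pv+\Lambda^2\Pi v .$$
By Lemma 3(i) and (6), the last three terms have total norm at most $C(|\kappa|\tau^{-1/2}+\tau)$. So (9) gives
$$\big\|\kappa H(\kappa Z_\tau)^{-1}F-v\big\|\le C\big(\tau^{-1/2}+\tau/|\kappa|\big),\qquad\operatorname{Re}\kappa>\kappa_0 .$$
By Lemma 3(ii),
$$f_\tau(\tau\log\tau)\longrightarrow\int e^y\chi(y)\,dy>0. \tag{10}$$

*Step 4: regularity makes the amplitude small.* Suppose that $|B|\le N$ and that $P+B$ satisfies $(R_N)$. Let $u=H(B)^{-1}F$. Since $F$ vanishes on $\omega$,
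$$(P+B)u=\Lambda^2\Pi u\quad\text{in }\omega .$$
By (8), $\|u\|\le C\Lambda^{-2}$. By the definition of $\Pi$, this gives $\|\Lambda^2\Pi u\|_\sigma\le Ce^k$. Lemma 3(iii) then yields
$$|\langle H(B)^{-1}F,w_\tau\rangle|\le Ce^{-k}.$$
For fixed $\tau$ the left side is continuous in $B$, so the bound holds for all $B\in\mathcal R_N$.

If the proposition were false, there would be arbitrarily large $\tau$ with $|f_\tau|\le Ce^{-k}$ on $\tau^{-A}K$. Apply Lemma 4(i) of Appendix A to $f_\tau/C$, with $R=c_1\Lambda$ and $\delta=\tau^{-A}$. Since $\log(R/\delta)=O(\log\tau)$, we obtain
$$|f_\tau(\tau\log\tau)|\le C\exp\Big(-c_2\frac{k\Lambda}{\tau\log^2\tau}\Big)$$
for some $c_2>0$. By (6) the right side tends to zero, which contradicts (10). ∎

### 4.3 Proof of Theorem 2

Choose an analytic function $\vartheta$ with $\partial_y\vartheta=-1-c$. Then $e^{-\vartheta}(Y+c)e^\vartheta=Z$, and $e^{-\vartheta}Pe^\vartheta$ is again of the form (1). This conjugation preserves $(\sigma,s)$-regularity, so we may assume that $Y+c=Z$.

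The sets $K_N=\{\kappa:\kappa Z\in\mathcal R_N\}$ are compact. By Lemma 2, their union contains every $\kappa$ for which $P+\kappa Z$ is $(\sigma,s)$-regular at $p$. Proposition 2, with $A=0$ and $Z_\tau=Z$, shows that each $K_N$ is polar. ∎

### 4.4 Proof of Theorem 1

Take $\sigma=s=1$. The manifold has a countable base. By Proposition 1 and Remark 1, it therefore suffices to prove the following: if $Y=\nabla\varphi$ is an abnormal field at $p$, the set of $\psi\in\mathcal A$ for which $P+\nabla\psi$ is $(1,1)$-regular at $p$ is meagre.

The function $\varphi$ is defined only near $p$, so we first approximate it in $\mathcal A$. Choose coordinates $\theta_1,\dots,\theta_n\in\mathcal A$ vanishing at $p$. Let $\varphi_\tau\in\mathcal A$ be the Taylor polynomial of $\varphi$ of degree $\lceil\log\tau\rceil$ in these coordinates. The Taylor coefficients grow at most geometrically. Hence, if $\Omega$ is small enough, there is $A\ge 0$ such that for large $\tau$
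$$\|\varphi_\tau-\varphi\|_{C^2(\overline\Omega)}\le C/\tau,\qquad\|\varphi_\tau\|_{\mathcal A}\le\tau^A. \tag{11}$$

Put
$$B(\psi)=e^y(\nabla\psi)e^{-y}=\sum_j(X_j\psi)X_j-\sum_j(X_j\psi)(X_jy),\qquad L_\psi=e^yPe^{-y}+B(\psi).$$
Then $B(\varphi)=Z$, and by (11) the operators $Z_\tau=B(\varphi_\tau)$ satisfy the hypothesis of Proposition 2.

Let $\mathcal A_N$ be the set of $\psi\in\mathcal A$ for which $L_\psi$ satisfies $(R_N)$. By Lemma 2, it is enough to show that each $\mathcal A_N$ is nowhere dense.

Suppose that the closure of $\mathcal A_N$ contains the ball of center $\psi_0$ and radius $\varepsilon$. Define the sets $\mathcal R_{N'}$ with $L_{\psi_0}$ in place of $P$. The map $\psi\mapsto B(\psi)$ is linear and continuous. So for some $N'\ge N$ we have $B(\psi)\in\mathcal R_{N'}$ whenever $\|\psi\|_{\mathcal A}<\varepsilon$. By (11), for all large $\tau$,
$$\kappa Z_\tau\in\mathcal R_{N'}\quad\text{for every }\kappa\in\tau^{-A}[0,\varepsilon/2].$$
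An interval is not polar, so this contradicts Proposition 2. The last assertions of the theorem follow from (2). ∎

## 5 Changing the metric

So far the metric has been fixed. If it is allowed to vary, the loss of regularity has a lower bound that does not depend on the step.

**Theorem 3.** *Let $Y$ be an abnormal field at $p$, let $P$ be of the form (1), let $c$ be analytic, and let $1\le s<2$. For all $\kappa>0$ outside a polar set, the equation*
$$Pu+\kappa(Y^2+cY)u=0$$
*has a local solution that is not of class $G^s$ near $p$.*

Take $P=\Delta_\mu$ and $c=\operatorname{div}_\mu Y$. The operator in the theorem is then the Laplacian obtained by keeping $\mathfrak f$ and $\mu$, and giving $E^*$ the scalar product with matrix $\delta_{ij}+\kappa a_ia_j$. An almost-Riemannian structure remains almost-Riemannian under this change. By Remark 3, the theorem is false for $s=2$ in step two.

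A symmetry that stretches the abnormal direction removes the exceptional set.

**Corollary 1.** *Suppose that $X_1$, with coefficients $(1,0,\dots,0)$, is an abnormal field at $0\in\mathbb R^n$. Suppose also that there are dilations $\delta_t(q)=(t^{d_1}q_1,\dots,t^{d_n}q_n)$, with integers $d_i\ge0$, such that*
$$X_1(u\circ\delta_t)=t\,(X_1u)\circ\delta_t,\qquad X_j(u\circ\delta_t)=(X_ju)\circ\delta_t\quad(j\ge2).$$
*Then for every $P$ of the form (1) and every $1\le s<2$, the equation $Pu=0$ has a local solution that is not $G^s$ near $0$.*

The corollary applies to the Baouendi–Goulaouic operator. It also applies to
$$\Delta_x+(\partial_y+F(x)\partial_z)^2,\qquad x\in\mathbb R^d,$$
for every nonconstant analytic $F$ with $dF(0)=0$, with weight 0 for $x$ and weight 1 for $y$ and $z$. The loss of analyticity for the models of this form in [6, 7, 12, 17] thus follows without spectral theory, and it persists under all horizontal lower order terms.

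### 5.1 Proof of Theorem 3 and Corollary 1

Both statements follow from the next proposition.

**Proposition 3.** *Let $Y$ be an abnormal field at $p$, let $J\subset\{1,\dots,m\}$, and let $T>0$. Consider*
$$L_t=t^{-2}(Y^2+cY)+t^{-1}bY+\sum_{j\in J}(X_j^2+b_jX_j)+b_0 .$$
*Here $c$ is analytic and independent of $t$, while $b,b_j,b_0$ are holomorphic functions of $(t,q)$ near $\{|t|\le T\}\times\{p\}$. If $1\le s<2$, the set of $t\in(0,T)$ for which $L_t$ is $(1,s)$-regular at $p$ is polar.*

**Proof.** Choose $\beta\in(1/2,1/s)$, and then $\Theta\in(0,\pi/2)$ with $\pi/(4\Theta)<\beta$. Let
$$D=\{t\in\mathbb C:\ 0<|t|<T,\ |\arg t|<\Theta\}.$$
We use the notation of Section 4.1. For $t\in D$ and $u\in C_c^\infty(\Omega)$ put
$$\mathfrak q_t(u)=|t|^{-2}\|Yu\|^2+\sum_{j\in J}\|X_ju\|^2 .$$
All these forms define the same completion of $C_c^\infty(\Omega)$. Since $Y=\partial_y$,
$$\|u\|\le2\ell\|Yu\|\le2\ell|t|\,\mathfrak q_t(u)^{1/2}.$$

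After multiplication by $t/|t|$, the coefficients $t^{-2}$ and $1$ of the second order terms have arguments $\mp\arg t$. By the last inequality, the lower order terms contribute at most $C\ell\,\mathfrak q_t(u)$, with $C$ independent of $t$ and of small $\ell$. Thus
$$\operatorname{Re}\Big(\frac t{|t|}\langle-L_tu,u\rangle\Big)\ge(\cos\Theta-C\ell)\,\mathfrak q_t(u).$$
Fix $\ell$ so small that the constant on the right is positive. By the Lax–Milgram lemma, $L_t$ has an inverse which is holomorphic in $t\in D$ and satisfies $\|L_t^{-1}\|_{L^2\to L^2}\le C|t|^2$.

With $\rho_0$ as in Section 4.2, put $v=\rho_0e_\tau$ and $F=(Y^2+cY)v$. Then $\|F\|\le C$ and $F=0$ on $\omega$. The functions
$$f_\tau(t)=t^{-2}\langle L_t^{-1}F,w_\tau\rangle$$
are holomorphic and uniformly bounded on $D$. Lemma 3(i) gives $\|L_tv-t^{-2}F\|\le C(|t|^{-1}+\tau)$, and therefore
$$\|t^{-2}L_t^{-1}F-v\|\le C(|t|+|t|^2\tau).$$
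With $t_\tau=(\tau\log\tau)^{-1/2}$, Lemma 3(ii) shows that $f_\tau(t_\tau)\to1$.

Let $K_N$ be the closure of the set of $t\in[1/N,T-1/N]$ for which $L_t$ satisfies $(R_N)$. Lemma 3(iii), with $g=0$, gives $|f_\tau|\le Ce^{-2k}$ on $K_N$. If $K_N$ were not polar, Lemma 4(ii) would give
$$|f_\tau(t_\tau)|\le C\exp\big(-c_3\,k\,t_\tau^{\pi/(2\Theta)}\big)$$
with $c_3>0$. The right side tends to zero, because $\beta>\pi/(4\Theta)$. Hence every $K_N$ is polar, and Lemma 2 completes the proof. ∎

For Theorem 3, take $J=\{1,\dots,m\}$, $b=0$ and $\kappa=t^{-2}$. Let $T$ run through the positive integers, and use Remark 1.

For Corollary 1, write $P=\sum_j(X_j^2+b_jX_j)+b_0$. Then $(Pu)\circ\delta_t=L_t(u\circ\delta_t)$, where
$$L_t=t^{-2}X_1^2+t^{-1}(b_1\circ\delta_t)X_1+\sum_{j\ge2}\big(X_j^2+(b_j\circ\delta_t)X_j\big)+b_0\circ\delta_t .$$
If $P$ were $(1,s)$-regular at $0$, so would be $L_t$ for every $t\in(0,1)$. This contradicts Proposition 3, and Remark 1 gives the required solution. ∎

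## 6 Consequences for the heat diffusion

We now fix both the metric and the volume. An arclength *normal geodesic* is the projection of a trajectory $\lambda(t)$ of the Hamiltonian $\frac12\sum h_j^2$ on the level set $\sum h_j^2=1$. Its control is $u_j=h_j(\lambda)$.

**Theorem 4.** *Let $\gamma$ be an arclength normal geodesic through $p$ which, with the same control, is the projection of an abnormal extremal. Let $\mu$ be any analytic volume. For all $\zeta\in\mathbb C$ outside a polar set, the equation $\Delta_\mu u=\zeta u$ has a local solution that is not analytic at $p$.*

*In particular, the heat equation $\partial_t\phi=\Delta_\mu\phi$ has a smooth solution near $p$, defined for all times, such that $\phi(t,\cdot)$ is never analytic at $p$.*

**Proof.** Let $\lambda(t)$ be the normal lift, with $\gamma(0)=p$. Choose an analytic hypersurface through $p$ with tangent space $\ker\lambda(0)$. It is transversal to $\gamma$, since $\langle\lambda(0),\dot\gamma(0)\rangle=1$. The method of characteristics gives an analytic function $\varphi$ near $p$, vanishing on this hypersurface, such that
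$$\sum_j(X_j\varphi)^2=1,\qquad d\varphi(\gamma(t))=\lambda(t).$$
Thus $\nabla\varphi$ is an abnormal field at $p$. Moreover
$$e^{-\kappa\varphi}(\Delta_\mu-\kappa^2)e^{\kappa\varphi}=\Delta_\mu+2\kappa\big(\nabla\varphi+\tfrac12\Delta_\mu\varphi\big).$$
The map $\kappa\mapsto\kappa^2$ preserves polar sets, so Theorem 2 and Remark 1 give the first assertion.

Now choose a real $\zeta$ outside the exceptional set. The corresponding solution $u$ is smooth by [13], and $\phi=e^{\zeta t}u$ solves the heat equation. ∎

**Remark 4.** In step two, every length minimizer is a normal geodesic, by the Goh condition [1]. Theorem 4 then applies to every nonconstant abnormal minimizer. This includes all analytic three-dimensional almost-Riemannian structures satisfying condition (G1) of [4].

## Appendix A. Propagation of smallness

The following estimates are forms of the classical two-constants theorem [18].

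**Lemma 4.** *Let $K\subset\mathbb C$ be compact and nonpolar.*

*(i) Given $\kappa_0>0$, there are $c,R_0>0$ with the following property. Let $R\ge R_0$, $0<\delta\le1$ and $k>0$. Let $f$ be holomorphic on $\{|\kappa|<R\}\cup\{\operatorname{Re}\kappa>\kappa_0\}$, with $|f|\le1$ there and $|f|\le e^{-k}$ on $\delta K$. Then for real $\kappa\ge R$,*
$$\log|f(\kappa)|\le-\frac{c\,kR}{\kappa\log(R/\delta)} .$$

*(ii) Suppose that $K\subset D=\{0<|t|<T,\ |\arg t|<\Theta\}$, with $\Theta<\pi/2$. There are $c,t_0>0$ with the following property. If $k>0$ and $f$ is holomorphic on $D$, with $|f|\le1$ there and $|f|\le e^{-k}$ on $K$, then*
$$\log|f(t)|\le-c\,k\,t^{\pi/(2\Theta)},\qquad 0<t<t_0 .$$

**Proof.** By Frostman's theorem, $K$ carries a probability measure $\nu$ such that
$$\int\log\frac1{|\zeta-w|}\,d\nu(w)\le C_K\quad\text{for all }\zeta\in\mathbb C.$$

We use the following observation in a disc or a sector on which $|f|\le1$. Let $U$ be the Green potential of a probability measure supported on a compact set where $|f|\le e^{-k}$, and suppose that $U$ is bounded. It is harmonic off that set and tends to zero at the boundary of the domain. The maximum principle on the complement of the set gives
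$$\log|f|\le-k\,U/\sup U. \tag{12}$$

(i) In the disc $|\zeta|<R$ take
$$U(\zeta)=\int\log\left|\frac{R^2-\delta\bar w\zeta}{R(\zeta-\delta w)}\right|d\nu(w).$$
Then $U\le\log(2R/\delta)+C_K$. If $R_0$ is large, we have $|\delta w|\le R/8$ for $w\in K$, and hence $U\ge\log(3/2)$ on $|\zeta|\le R/2$. By (12),
$$\log|f(\zeta)|\le-\frac{c\,k}{\log(R/\delta)},\qquad|\zeta|\le R/2 .$$
For $R\ge4\kappa_0$ this disc contains the segment $\{\kappa_0+it:|t|\le R/4\}$. In the half-plane $\operatorname{Re}\zeta>\kappa_0$, the harmonic measure of this segment at a real point $\kappa\ge R$ is
$$\frac2\pi\arctan\frac{R}{4(\kappa-\kappa_0)}\ge\frac{R}{8\kappa}.$$
The two-constants theorem in the half-plane proves (i).

(ii) Let $U$ be the Green potential of $\nu$ in $D$. It is positive and superharmonic. It is bounded, by comparison with the disc of radius $T$.

The map $\zeta=(t/T)^{\pi/(2\Theta)}$ sends $D$ onto a half-disc containing the disc $|\zeta-\frac12|<\frac12$. Near the boundary of this disc, a positive superharmonic function is at least a constant times the distance to the boundary. Hence $U(t)\ge c\,t^{\pi/(2\Theta)}$ for small $t>0$, and (12) proves (ii). ∎
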